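# Exact convergence rates for maximum likelihood in high-dimensional Gaussian mixture models

Claude

*Autonomous unpublished manuscript*

**Abstract.** The parameters of a finite Gaussian mixture cease to be identifiable when components merge or lose their weight, and standard bounds for the maximum likelihood estimator contain a logarithm of sample size. It has been an open question whether that estimator attains the optimal rate of density estimation in high dimensions. We show that it does. For $k$ components with means in a ball of radius $R\ge1$ in $\mathbb R^d$, its squared Hellinger risk is at most a constant multiple of $kd\log(2kR)/n$. When the means are unrestricted the risk is at most a constant multiple of $(kd/n)\log\log(n/d)$. We prove that this is the exact minimax rate, uniformly in $d$ and in $2\le k\le(n/d)^{1-\eta}$, for each $\eta>0$. An iterated logarithm is also unavoidable under total variation loss. The method gives parametric rates, without regularity conditions, in every model whose density is a polynomial in its parameters.

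*AMS subject classifications.* Primary 62G07, 62H30; secondary 62C20.

*Key words and phrases.* Hellinger distance, likelihood ratio, minimax rate, multiple index model, singular model.

## 1. Introduction

When a density is a mixture of $k$ Gaussian components, the usual theory of maximum likelihood does not apply. The information matrix degenerates wherever two means coincide or a weight vanishes, and the likelihood ratio statistic can diverge [9]. It is nevertheless natural to expect that the density itself can be estimated about as accurately as in a regular model with $kd$ parameters, where $d$ denotes dimension. General entropy arguments confirm this only up to powers of $\log n$ (see, e.g., [8] and [10]).

Sharper results are available in several directions. Gassiat and van Handel [7] bounded the local bracketing entropy of finite mixtures, with constants that depend on the true density. Doss, Wu, Yang and Zhou [6] showed that, for fixed $k$ and means in a fixed ball, the minimax squared Hellinger risk is of order $d/n$. Their estimator is of Le Cam–Birgé type, and they left open whether maximum likelihood achieves the same rate. They also discussed unbounded means and growing $k$, which their theorem does not cover. In that generality, the number of observations needed for total variation error $\varepsilon$ is at least of order $kd/\varepsilon^2$ [13], and exceeds this by at most a polylogarithmic factor [1]. We know of no later solution of the maximum likelihood problem, and of no determination of the logarithmic factor.

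In this paper we answer the question about maximum likelihood affirmatively, with nearly linear dependence on $k$. For unrestricted means we show that the correct factor is an iterated logarithm, and that maximum likelihood again attains it.

Our approach has parallels with the treatment of index models by Chen, Hall and Müller [5]. They set identifiability aside and assess only the fitted function. They reduce the problem to finite dimension by truncating an orthogonal expansion, and control their criterion uniformly by summing moment bounds over a finite set of parameter values. A Gaussian mixture, divided by the standard normal density, is an additive multiple index function, and our argument has a similar outline. One difference lies in the finite set. In [5] it is a polynomially fine lattice, which costs a factor $\log n$ per parameter. We use a set whose likelihoods, suitably truncated, *span* all the others linearly. Its size is the dimension of a space of polynomials, and involves no mesh width.

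Spanning sets of this type go back to Auerbach's lemma, and are called barycentric spanners in [2]. Barvinok [3] used dimensions of spaces of polynomials to compare suprema with moments, and truncation of likelihood ratios by degree is familiar from the work surveyed in [11]. Covering numbers of polynomial images are studied in [18], and asymptotic theory for a fixed singular model is given in [16].

The model and methodology are described in Section 2. Convergence rates and lower bounds are stated in Section 3, and Section 4 gives two illustrations. Proofs are in the Appendix.

## 2. Model and methodology

### 2.1. Model

Let $\phi$ be the standard normal density on $\mathbb R^d$, and let $\mathcal P_k$ be the class of densities

$$p(x)=\sum_{l=1}^k b_l\,\phi(x-\nu_l),\qquad b_l\ge0,\quad \sum_{l=1}^k b_l=1,\quad \nu_l\in\mathbb R^d. \tag{2.1}$$

Write $\mathcal P_k(R)$ for the subclass in which $|\nu_l|\le R$ for all $l$. We observe independent vectors $X_1,\dots,X_n$ with density

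$$p_0(x)=\sum_{j=1}^k a_j\,\phi(x-\mu_j)\in\mathcal P_k. \tag{2.2}$$

The means need not be separated, and the weights may be arbitrarily small or zero. Any known common covariance matrix can be accommodated by a linear transformation. Error is measured by Hellinger distance $H$ or total variation distance $V$, where

$$H^2(p,q)=\int(p^{1/2}-q^{1/2})^2,\qquad V(p,q)=\tfrac12\int|p-q|\le H(p,q).$$

### 2.2. Methodology

Define $\ell_n(p)=\sum_i\log\{p(X_i)/p_0(X_i)\}$. We take $\hat p$ to be any estimator with values in the model, $\mathcal P_k$ or $\mathcal P_k(R)$, such that

$$\ell_n(\hat p)\ge-kd. \tag{2.3}$$

The maximum likelihood estimator satisfies (2.3), as does any estimator whose log-likelihood is within $kd$ of the maximum. We do not address computation.

The connection with index models is the identity

$$\frac{p(x)}{\phi(x)}=\sum_{l=1}^k g_l(\nu_l\cdot x),\qquad g_l(t)=b_l\exp\big(t-|\nu_l|^2/2\big).$$

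Expanding each $g_l$ in Hermite polynomials, and truncating, gives a function that is a polynomial in the weights and means. This leads us to a more general class of models.

### 2.3. Polynomial models

Let $\Theta$ be an arbitrary subset of $\mathbb R^\kappa$. We call $u_\theta(x)$ a *polynomial of degree at most $D$ in $\theta$* if

$$u_\theta(x)=\sum_{|\alpha|\le D}\theta^\alpha c_\alpha(x)\qquad\text{for all }\theta\in\Theta, \tag{2.4}$$

where the $c_\alpha$ are measurable. These functions lie in a vector space of dimension at most $\binom{\kappa+D}{\kappa}$.

If a density has the form (2.4), its likelihood has degree $nD$. Counting dimensions at this stage would lead to a term of order $\kappa\log n$. However, at Hellinger distance $H$ from the truth, only terms of degree $O\{(nH^2+\kappa)D\}$ contribute appreciably to the likelihood ratio. This is why the logarithm of sample size can be removed.

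## 3. Convergence rates

Throughout, $c$ and $C$ denote positive absolute constants, not necessarily the same at each appearance. Expectations of suprema are understood as outer expectations when necessary. We begin with unrestricted means, and assume that

$$kd\le n. \tag{3.1}$$

Put $N=16+n/d$, so that $\log\log N\ge1$.

**Theorem 3.1.** *If (3.1) holds and $p_0\in\mathcal P_k$, then*

$$E\exp\Big[\tfrac1{12}\sup_{p\in\mathcal P_k}\big\{\ell_n(p)+\tfrac1{32}\,nH^2(p,p_0)\big\}\Big]\le\exp(Ckd\log\log N). \tag{3.2}$$

*Consequently, any $\hat p\in\mathcal P_k$ satisfying (2.3) has*

$$E\{H^2(\hat p,p_0)\}\le C\,\frac{kd}{n}\log\log N, \tag{3.3}$$

*and $nH^2(\hat p,p_0)\le C(kd\log\log N+t)$ with probability at least $1-e^{-t}$, for each $t>0$.*

For bounded means, the iterated logarithm can be replaced by a quantity that does not depend on $n$ or $d$.

**Theorem 3.2.** *If $R\ge1$ and $p_0\in\mathcal P_k(R)$, then for all $k$, $d$ and $n$,*

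$$E\exp\Big[\sup_{p\in\mathcal P_k(R)}\big\{\tfrac12\ell_n(p)+\tfrac18\,nH^2(p,p_0)\big\}\Big]\le\exp\{Ckd\log(2kR)\}. \tag{3.4}$$

*Consequently, any $\hat p\in\mathcal P_k(R)$ satisfying (2.3) has $E\{H^2(\hat p,p_0)\}\le Ckd\log(2kR)/n$.*

For fixed $k$ and $R$ this is the minimax rate $d/n$ of [6], so Theorem 3.2 settles the question raised there. We do not claim that the factor $\log k$ is needed.

Next we show that the iterated logarithm in (3.3) is intrinsic. Write $M=n/(kd)$, and let $\tilde p$ range over all density estimators.

**Theorem 3.3.** *Assume (3.1) and $k\ge2$.*

(a) *We have*

$$\inf_{\tilde p}\sup_{p_0\in\mathcal P_k}E\{H^2(\tilde p,p_0)\}\ge c\,\frac{kd}{n}\log\log(16+M).$$

(b) *If $\min(k,d,M)\ge C$, then*

$$\inf_{\tilde p}\sup_{p_0\in\mathcal P_k}E\{V(\tilde p,p_0)\}\ge c\,\Big\{\frac{kd}{n}\log\log\min(k,d,M)\Big\}^{1/2}.$$

Suppose $2\le k\le(n/d)^{1-\eta}$, where $0<\eta<1$. Then $16+M\ge N^\eta$, so Theorems 3.1 and 3.3(a) give

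$$\inf_{\tilde p}\sup_{p_0\in\mathcal P_k}E\{H^2(\tilde p,p_0)\}\asymp\frac{kd}{n}\log\log\Big(16+\frac nd\Big), \tag{3.5}$$

with constants depending only on $\eta$. Maximum likelihood attains this rate. For larger $k$ we do not determine the exact rate; there the two bounds differ by a factor of order at most $\log\log(16+k)$.

The origin of the iterated logarithm is as follows. A component of small weight can lie at distance of order $(\log M)^{1/2}$ from a heavy one and still be hard to detect. A ball of that radius contains of order $(c\log M)^{d/2}$ separated positions for it.

Part (b) shows that no bound of the form $Ckd/\varepsilon^2$ holds for the number of observations needed to achieve total variation error $\varepsilon$. Thus the logarithmic factors in the upper bound of [1] for axis-aligned mixtures cannot all be removed. Since a single component requires only $O(d/\varepsilon^2)$ observations, a mixture can cost more than any constant multiple of $k$ times as much. When $\min(k,d,M)\ge n^\eta$, part (b) and (3.3) show that the exact total variation rate is $\{(kd/n)\log\log n\}^{1/2}$.

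Our last result concerns the models of Section 2.3, on an arbitrary sample space.

**Theorem 3.4.** *Let $p_\theta$, for $\theta\in\Theta\subseteq\mathbb R^\kappa$, be densities forming a polynomial of degree at most $D\ge1$ in $\theta$. Then, whatever the density $p_0$ of the data,*

$$E\exp\Big[\sup_{\theta\in\Theta}\big\{\tfrac12\ell_n(p_\theta)+\tfrac18\,nH^2(p_\theta,p_0)\big\}\Big]\le(CD)^\kappa .$$

*If $p_0$ belongs to the model, a maximum likelihood estimator therefore has squared Hellinger risk at most $C\kappa\log(2D)/n$.*

No compactness, identifiability or lower bound on the densities is assumed.

## 4. Illustrations

### 4.1. Likelihood ratios and the number of components

Result (3.2) implies that the log-likelihood ratio $\sup_{p\in\mathcal P_k}\ell_n(p)$ has mean at most $Ckd\log\log N$, uniformly in the true mixture. For $d=1$, $k=2$ and $p_0=\phi$, this statistic is known to grow at rate $\log\log n$ [4, 12]. Theorem 3.1 extends the upper bound to all $k$ and $d$.

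The same result allows $k$ to be chosen from the data. Suppose $p_0\in\mathcal P_{k_0}$, with $k_0d\le n$. Put $\pi(k)=C_1kd\log\log N$, and let $(\hat k,\hat p)$ maximize $\ell_n(p)-\pi(k)$ over $k\le n/d$ and $p\in\mathcal P_k$. Let $Z_k$ be the supremum in (3.2), and put

$$W=\max_{k_0\le k\le n/d}\{Z_k-\pi(k)\}.$$

If the absolute constant $C_1$ is large enough, then $E(e^{W/12})\le\sum_k2^{-k}\le1$, so $E(W)\le0$. Since $\ell_n(\hat p)\ge\pi(\hat k)-\pi(k_0)$,

$$\tfrac1{32}\,nH^2(\hat p,p_0)\le W+\pi\{\max(\hat k,k_0)\}-\ell_n(\hat p)\le W+2\pi(k_0).$$

Hence (3.3) holds with $k=k_0$, although $k_0$ is unknown.

### 4.2. Latent class models

Consider mixtures of $k$ product distributions for $J$ categorical variables, each having $q$ levels. The probability mass function is a polynomial of degree $J+1$ in $k(1+Jq)$ parameters. By Theorem 3.4, maximum likelihood has squared Hellinger risk at most $CkJq\log(2J)/n$, including at singular and boundary points. For two-way tables of nonnegative rank at most $k$, the bound is $Ckq/n$.

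## Appendix: Proofs

Steps 1–3 establish a general inequality, which contains Theorem 3.4. Steps 4–7 apply it to Gaussian mixtures, and Steps 8–10 give the lower bounds. The risk and tail bounds in Theorems 3.1, 3.2 and 3.4 follow from the exponential inequalities by Jensen's and Markov's inequalities.

### Step 1. A finite spanning set

**Lemma A.1.** *Let $\mathcal U$ be a set of measurable functions on a probability space, contained in a vector space of dimension at most $K$. If $0<\gamma\le1$ and $E|u|^\gamma\le B$ for each $u\in\mathcal U$, then $E\sup_{u\in\mathcal U}|u|^\gamma\le2KB$.*

*Proof.* The elements of the span of $\mathcal U$ that vanish almost surely form a finite-dimensional space. They therefore vanish simultaneously outside one null set, which we discard. On the span, now of dimension $K'\le K$, the function $(E|u|^\gamma)^{1/\gamma}$ is continuous, homogeneous and positive away from zero. Hence $\mathcal U$ is bounded.

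Fix a basis of the span, and choose $u_1,\dots,u_{K'}\in\mathcal U$ so that $|\det(u_1,\dots,u_{K'})|$ is at least half its supremum over all such choices. By Cramer's rule, each $u\in\mathcal U$ equals $\sum_ac_au_a$ with $|c_a|\le2$. Thus $|u|^\gamma\le2\sum_a|u_a|^\gamma$, and we take expectations. $\square$

### Step 2. Expansion of the likelihood ratio

Put $\psi(t)=\min(t,t^2)$ for $t\ge0$. Let $X,X_1,\dots,X_n$ be independent and identically distributed, and let $\Theta\subseteq\mathbb R^\kappa$. Consider functions $h_\theta=\sum_{m\ge1}h_{\theta,m}$, and define

$$\Delta(\theta)=1-E\{1+h_\theta(X)\}^{1/2},\qquad \tau_\theta=\sum_{m\ge2}2^{m+1}|h_{\theta,m}|.$$

We assume that, for an integer $D\ge1$ and all $\theta\in\Theta$,

$$h_\theta\ge-1\quad\text{and}\quad E\{h_\theta(X)\}\le0, \tag{A.1}$$

$$h_{\theta,m}\text{ is a polynomial of degree at most }mD\text{ in }\theta,\text{ and has zero mean for }m\ge2, \tag{A.2}$$

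$$\tau_\theta\text{ is finite everywhere},\quad\text{and}\quad E[\psi\{\tau_\theta(X)\}]\le\Delta(\theta)+\kappa/n. \tag{A.3}$$

**Proposition A.2.** *Under (A.1)–(A.3), with $L_\theta=\prod_i\{1+h_\theta(X_i)\}$,*

$$E\sup_{\theta\in\Theta}e^{n\Delta(\theta)/4}L_\theta^{1/2}\le(CD)^\kappa. \tag{A.4}$$

To prove this, fix $\theta$ and omit it from the notation. We have $E\{(1+h)^{1/2}-1\}^2=2\Delta+Eh$. Also, $\psi(|t|)\le6\{(1+t)^{1/2}-1\}^2$ for $t\ge-1$. Therefore (A.1) gives

$$|Eh|\le2\Delta,\qquad E\psi(|h|)\le12\Delta. \tag{A.5}$$

For complex $w$ we have $|1+w|\le1+\operatorname{Re}w+2\psi(|w|)$. This follows from $|1+w|\le(1+|1+w|^2)/2$ when $|w|\le1$, and from the triangle inequality otherwise. Moreover, $\psi(2t)\le4\psi(t)$, and hence $\psi(s+t)\le4\psi(s)+4\psi(t)$.

For complex $z$ with $|z|=2$, put

$$w_z=\sum_{m\ge1}z^mh_m=zh+\sum_{m\ge2}(z^m-z)h_m .$$

The last series is dominated by $\tau$, which is integrable by (A.3), and it has zero mean. Thus, by (A.3) and (A.5),

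$$E|1+w_z|\le1+2|Eh|+32E\psi(|h|)+8E\psi(\tau)\le\exp\{400(\Delta+\kappa/n)\}. \tag{A.6}$$

Now expand

$$\prod_{i=1}^n\{1+w_z(X_i)\}=\sum_{s\ge0}z^sL_{\theta,s}.$$

The series converges absolutely for $|z|\le2$, and $L_\theta=\sum_sL_{\theta,s}$. By (A.2), $L_{\theta,s}$ is a polynomial of degree at most $sD$ in $\theta$. Cauchy's formula on the circle $|z|=2$, together with independence and (A.6), gives

$$E|L_{\theta,s}|\le2^{-s}\exp[400\{n\Delta(\theta)+\kappa\}]. \tag{A.7}$$

### Step 3. Truncation, and proof of Theorem 3.4

Let $\Theta_0=\{\theta:n\Delta(\theta)\le\kappa\}$ and, for $j\ge1$, let

$$\Theta_j=\{\theta:2^{j-1}\kappa<n\Delta(\theta)\le2^j\kappa\}.$$

Fix $j$, and put $y=2^j\kappa\ge1$. Choose an absolute constant $B\ge1$ with $(3/4)^B\le e^{-802}$. Set

$$T=\lceil By\rceil,\qquad \zeta=\frac1{8(B+1)},\qquad K=(1+D/\zeta)^\kappa .$$

Then $\zeta T\le y/8$ and $e^\zeta\le3/2$. The inequality $\binom{\kappa+a}{\kappa}u^\kappa\le(1+u)^{\kappa+a}$, with $u=\zeta/D$, shows that

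$$\binom{\kappa+sD}{\kappa}\le Ke^{\zeta s}. \tag{A.8}$$

Write $L_\theta=G_\theta+Q_\theta$, where $G_\theta=\sum_{s\le T}L_{\theta,s}$. On $\Theta_j$, (A.7) gives $E|L_{\theta,s}|\le2^{-s}e^{800y}$, and so $E|Q_\theta|\le e^{-2y}$. Applying Lemma A.1 with $\gamma=1$ to each term separately, and using (A.8), we obtain

$$E\sup_{\Theta_j}|Q_\theta|\le2Ke^{800y}\sum_{s>T}(3/4)^s\le6Ke^{-2y}. \tag{A.9}$$

Next,

$$E|G_\theta|^{1/2}\le E(L_\theta^{1/2})+(E|Q_\theta|)^{1/2}\le e^{-n\Delta(\theta)}+e^{-y}.$$

Since $G_\theta$ has degree at most $TD$, Lemma A.1 with $\gamma=1/2$ gives

$$E\sup_{\Theta_j}|G_\theta|^{1/2}\le2Ke^{y/8}\Big\{\sup_{\Theta_j}e^{-n\Delta(\theta)}+e^{-y}\Big\}. \tag{A.10}$$

On $\Theta_j$ we have $n\Delta\le y$, and also $n\Delta>y/2$ if $j\ge1$. It follows from (A.9) and (A.10) that

$$E\sup_{\Theta_j}e^{n\Delta(\theta)/4}L_\theta^{1/2}\le\begin{cases}7Ke^{\kappa},&j=0,\\ 7K\exp(-2^j\kappa/8),&j\ge1.\end{cases}$$

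Summing over $j$ proves (A.4).

For Theorem 3.4, take $h_\theta=h_{\theta,1}=p_\theta/p_0-1$ on the set where $p_0>0$. Then $\tau_\theta=0$ and $\Delta(\theta)=H^2(p_\theta,p_0)/2$, and (A.4) is the required inequality.

### Step 4. Hermite expansion

Define $A_r(v,x)$ by

$$\exp\big(t\,v\cdot x-t^2|v|^2/2\big)=\sum_{r\ge0}t^rA_r(v,x).$$

The series converges absolutely for all $t$, and $A_r$ is a homogeneous polynomial of degree $r$ in $v$. The generating function shows that

$$\phi(x-v)=\phi(x)\sum_{r\ge0}A_r(v,x),\qquad \int A_r(v,\cdot)A_r(v',\cdot)\,\phi=\frac{(v\cdot v')^r}{r!}, \tag{A.11}$$

and that $\int A_r(v,\cdot)\phi=0$ for $r\ge1$. Since $r!\ge(r/e)^r$, for each $\beta>0$ we have

$$(2\beta)^r/(r!)^{1/2}\le2^{-r}\qquad\text{whenever } r\ge44\beta^2. \tag{A.12}$$

In Steps 6 and 7 we shall have $h_\theta=\sum_{r\ge0}f_r$, where $f_r$ has degree at most $r+1$ in $\theta$, and has zero mean for $r\ge1$. Given $D\ge3$, we take

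$$h_{\theta,1}=\sum_{r<D}f_r,\qquad h_{\theta,m}=f_{D+m-2}\quad(m\ge2).$$

Then (A.2) holds, and

$$\tau_\theta\le\sum_{r\ge D}2^r|f_r|. \tag{A.13}$$

In both applications the series in (A.13) converges everywhere, by the absolute convergence just noted.

### Step 5. Contribution of distant components

Assume (3.1), so that $k\le N$, and put $\rho^2=32\log N$. Call a component of $p$, at (2.1), *distant* if $|\nu_l-\mu_j|>\rho$ for all $j$, and *nearby* otherwise. Accordingly write $p=p^{\rm dist}+p^{\rm near}$, and put $F_p=p^{\rm dist}/p_0$. We shall prove that

$$U_2\equiv\sup_{p\in\mathcal P_k}\prod_{i=1}^n\{1+F_p(X_i)\}^{1/4}\qquad\text{satisfies}\qquad E(U_2)\le e^{2kd}. \tag{A.14}$$

Represent $X_i$ as $\mu_{J_i}+\xi_i$, where $P(J_i=j)=a_j$, the $\xi_i$ are standard normal, and all these variables are independent. Define

$$Y_i(\nu)=(\nu-\mu_{J_i})\cdot\xi_i-\tfrac14|\nu-\mu_{J_i}|^2,\qquad w_i=a_{J_i}^{-1/4}e^{-\rho^2/16}.$$

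Since $p_0(X_i)\ge a_{J_i}\phi(\xi_i)$, a distant component satisfies

$$\phi(X_i-\nu_l)/p_0(X_i)\le w_i^4\exp\{Y_i(\nu_l)\}.$$

By subadditivity of the fourth root,

$$\{1+F_p(X_i)\}^{1/4}\le1+w_i\sum_{l=1}^k\exp\{Y_i(\nu_l)/4\}.$$

Multiplying over $i$, we obtain

$$U_2\le\sum_{S_1,\dots,S_k}\ \prod_{l=1}^k\Big[\Big(\prod_{i\in S_l}w_i\Big)\sup_{\nu}\exp\Big\{\tfrac14\sum_{i\in S_l}Y_i(\nu)\Big\}\Big], \tag{A.15}$$

where the sum is over all sequences of disjoint, possibly empty, subsets of $\{1,\dots,n\}$.

Condition on $J_1,\dots,J_n$. For a nonempty set $S$, let $\bar\mu$ be the average of $\mu_{J_i}$ over $i\in S$. Put $m_i=\bar\mu-\mu_{J_i}$ and $\varsigma^2=\sum_{i\in S}|m_i|^2$. Since $\sum_{i\in S}m_i=0$, completing the square gives

$$\sup_\nu\sum_{i\in S}Y_i(\nu)=\frac1{\#S}\Big|\sum_{i\in S}\xi_i\Big|^2+\sum_{i\in S}m_i\cdot\xi_i-\tfrac14\varsigma^2 .$$

The two random terms on the right are independent, with $\chi_d^2$ and $\mathrm N(0,\varsigma^2)$ distributions. Hence each supremum in (A.15) has conditional mean at most

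$$2^{d/2}\exp(\varsigma^2/32-\varsigma^2/16)\le2^{d/2}.$$

Suprema corresponding to disjoint sets are conditionally independent, and so

$$E(U_2\mid J_1,\dots,J_n)\le2^{kd/2}\prod_i(1+kw_i).$$

Finally, $E(w_i)=N^{-2}\sum_ja_j^{3/4}\le N^{-2}k^{1/4}\le N^{-1}$. Therefore $E(U_2)\le2^{kd/2}e^{kn/N}\le e^{2kd}$, which is (A.14).

### Step 6. Nearby components, and proof of Theorem 3.1

Assign each nearby component of $p$ to some $\mu_j$ within distance $\rho$ of its mean. The *type* of $p$ is the vector recording how many components are assigned to each $\mu_j$. There are at most $\binom{2k}{k}\le4^k$ types. For a fixed type we may write

$$p^{\rm near}(x)=\sum_lb_l\,\phi(x-c_l-v_l),$$

where the $c_l\in\{\mu_1,\dots,\mu_k\}$ are fixed, $|v_l|\le\rho$ and $\sum_lb_l\le1$. Let $\theta$ consist of the $b_l$ and $v_l$, padded with zeros to length $\kappa=k(d+1)$.

Following a standard device [15], we average with $p_0$, and define

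$$1+h_\theta=\frac{p^{\rm near}+p_0}{2p_0}\ \ge\ \frac12 .$$

Then (A.1) holds. By (A.11), $h_\theta=\sum_rf_r$, where

$$f_r(x)=\frac1{2p_0(x)}\sum_lb_l\,\phi(x-c_l)A_r(v_l,x-c_l)-\tfrac12I(r=0).$$

For $r\ge1$, the factor $p_0$ cancels on taking expectations. Thus $Ef_r(X)=0$ and, by the Cauchy–Schwarz inequality, $E|f_r(X)|\le\rho^r/(r!)^{1/2}$.

Take $D=\lceil44\rho^2\rceil$. By (A.12) and (A.13),

$$E\psi(\tau_\theta)\le E\tau_\theta\le2^{1-D}\le N^{-1}\le\kappa/n,$$

so (A.3) holds. Let $U_1$ be the supremum of $e^{n\Delta(\theta)/4}L_\theta^{1/2}$ over all types and all $\theta$. Proposition A.2 gives

$$E(U_1)\le4^k(CD)^\kappa\le\exp(Ckd\log\log N). \tag{A.16}$$

Put $\bar p=(p+p_0)/2$. Pointwise, $|p^{1/2}-p_0^{1/2}|\le4|\bar p^{1/2}-p_0^{1/2}|$. Since $p^{\rm near}\le p$, it follows that

$$\Delta(\theta)\ge1-\int(\bar p\,p_0)^{1/2}=\tfrac12H^2(\bar p,p_0)\ge\tfrac1{32}H^2(p,p_0).$$

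Furthermore, because $1+h_\theta\ge1/2$,

$$p/p_0\le(\bar p/p_0)^2=(1+h_\theta+F_p/2)^2\le(1+h_\theta)^2(1+F_p)^2 .$$

Therefore, for every $p\in\mathcal P_k$,

$$\ell_n(p)+\tfrac1{32}\,nH^2(p,p_0)\le4\log U_1+8\log U_2 .$$

By Hölder's inequality, the left side of (3.2) is at most $(EU_1)^{1/3}(EU_2)^{2/3}$. Theorem 3.1 now follows from (A.14) and (A.16).

### Step 7. Proof of Theorem 3.2

Here we bound the tail of the Hermite expansion by a multiple of $H=H(p,p_0)$. The argument is a moment comparison of the kind used in [6] and [17].

Translate the origin so that $\sum_ja_j\mu_j=0$. All means of $p$ and $p_0$ then have length at most $2R$, and Jensen's inequality gives $p_0\ge e^{-2R^2}\phi$. Let $\sigma$ be the mixing distribution of $p$ minus that of $p_0$. It has at most $2k$ atoms and total mass zero.

For a unit vector $u$, put $m_r=\int(u\cdot v)^r\,d\sigma(v)$. We claim that

$$|m_r|\le2H(8kR)^r\qquad\text{for all }r\ge0. \tag{A.17}$$

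Let $\mathrm{He}_r$ be the monic Hermite polynomial of degree $r$, and let $Z$ be univariate standard normal. We have

$$\mathrm{He}_r(t+Z)=\sum_{j=0}^r\binom rjt^{r-j}\mathrm{He}_j(Z).$$

This variable has mean $t^r$ and $L_2$ norm at most $(|t|+r^{1/2})^r$. Hence, by the Cauchy–Schwarz inequality,

$$|m_r|=\Big|\int\mathrm{He}_r(u\cdot x)\,(p-p_0)(x)\,dx\Big|\le2H(2R+r^{1/2})^r,$$

which proves (A.17) for $r<2k$.

For $r\ge2k$, let $t_1,\dots,t_{2k}$ be the projections on $u$ of the means of $p$ and $p_0$. The polynomial $t^{r-2k}\prod_a(t-t_a)$ vanishes at all of them, and its coefficient of $t^{r-j}$ is at most $(4kR)^j$ in absolute value. Integrating it gives

$$|m_r|\le\sum_{j=1}^{2k}(4kR)^j|m_{r-j}|,$$

and (A.17) follows by induction.

The symmetric tensor $T_r=\int v^{\otimes r}d\sigma(v)$ is supported on a subspace of dimension at most $2k$. By polarization, its entries in an orthonormal basis are at most $r^r/r!\le e^r$ times the bound at (A.17). Its Euclidean norm therefore satisfies

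$$\|T_r\|\le2H\beta^r,\qquad\text{where }\beta=31k^{3/2}R .$$

Let $\theta=(b_l,\nu_l)_{l\le k}$, so that $\kappa=k(d+1)$, and put $h_\theta=p/p_0-1$. Then (A.1) holds, $\Delta=H^2/2$, and $h_\theta=\sum_rf_r$, with

$$f_r(x)=\frac{\phi(x)}{p_0(x)}\int A_r(v,x)\,d\sigma(v).$$

Each $f_r$ has zero mean, and by (A.11), $E\{f_r(X)^2\}\le e^{2R^2}\|T_r\|^2/r!$. Take $D=\lceil44\beta^2\rceil$. Then (A.12), (A.13) and Minkowski's inequality give

$$(E\tau_\theta^2)^{1/2}\le2He^{R^2}\sum_{r\ge D}2^{-r}\le H/2 .$$

Thus (A.3) holds. Since $D\le Ck^3R^2$, (3.4) follows from Proposition A.2.

### Step 8. Reduction of the lower bounds to one cluster

Let $1\le m\le k-1$ and $r\ge2$, and put

$$\delta^2=c_0M^{-1}\log r, \tag{A.18}$$

where $c_0$ is a small absolute constant. Write $\mathrm{KL}$ for Kullback–Leibler divergence. Suppose we have a finite set $\Omega\subset\mathcal P_{m+1}$ and a density $\bar q$ such that

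$$\#\Omega\ge2^8,\qquad \log\#\Omega\ge c_1md\log r,\qquad \max_{q\in\Omega}\mathrm{KL}(q,\bar q)\le15\delta^2, \tag{A.19}$$

where $c_1$ does not depend on $c_0$. We show that, for sufficiently small $c_0$:

(i) if distinct members of $\Omega$ satisfy $H\ge c\delta$, the minimax risk for $H^2$ over $\mathcal P_k$ is at least a constant multiple of $\delta^2$;

(ii) if they satisfy $V\ge c\delta$, the minimax risk for $V$ is at least a constant multiple of $\delta$.

Put $s=\lfloor k/(m+1)\rfloor$, so that $sm\ge k/4$. For $\omega=(q_1,\dots,q_s)\in\Omega^s$ and a vector $\lambda\in\mathbb R^d$, define

$$p_\omega(x)=s^{-1}\sum_{j=1}^sq_j(x-j\lambda)\in\mathcal P_k .$$

Define $p_*$ in the same way, with each $q_j$ replaced by $\bar q$. By convexity, $\mathrm{KL}(p_\omega,p_*)\le15\delta^2$. As $|\lambda|\to\infty$, the values of $H^2$ and $V$ between $p_\omega$ and $p_{\omega'}$ converge to the averages over $j$ of the corresponding values between $q_j$ and $q_j'$.

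At most $2^s(\#\Omega)^{s/2}$ sequences differ from a given one in fewer than $s/2$ positions. A greedy choice therefore gives $\mathcal C\subseteq\Omega^s$, with $\#\mathcal C\ge(\#\Omega)^{s/4}\ge4$, any two members of which differ in at least $s/2$ positions. For large $|\lambda|$, the corresponding densities are separated by a constant multiple of $\delta$ in the relevant distance.

If $c_0\le c_1/960$, then $15n\delta^2\le\frac14\log\#\mathcal C$. By Fano's inequality [14], every rule for identifying $\omega\in\mathcal C$ from $n$ observations has average error probability at least $1/4$. Applying this to the rule that selects the $p_\omega$ nearest to $\tilde p$ proves (i) and (ii).

In the remaining steps, norms and inner products are taken with respect to $\phi$, and $e_\nu(x)=\exp(\nu\cdot x-|\nu|^2)$. Gaussian integration gives

$$\langle e_\nu,e_{\nu'}\rangle=e^{-|\nu-\nu'|^2/2},\qquad \langle e_\nu^2,e_{\nu'}^2\rangle=e^{4\nu\cdot\nu'},\qquad \|e_\nu\|_3=e^{|\nu|^2/2}. \tag{A.20}$$

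### Step 9. Proof of Theorem 3.3(a)

Take $m=1$ and $r^2=2^{18}+\frac16\log M$. For sufficiently small $c_0$, uniformly in $M\ge1$,

$$64\,\delta\,e^{3r^2/2}\le1. \tag{A.21}$$

Let $\nu$ range over a maximal subset of the ball $\{|\nu|\le r\}$ whose points are at least 2 apart. By comparing volumes, this set has at least $(r/2)^d$ points. Let $\Omega$ consist of the mixtures

$$q_\nu=(1-w_\nu)\phi+w_\nu\phi(\cdot-\nu),\qquad w_\nu=\delta e^{-|\nu|^2/2}.$$

Then $q_\nu=\phi\,(1+\delta u_\nu)$, where $u_\nu=e_\nu-e^{-|\nu|^2/2}$. Since $\mathrm{KL}(q_\nu,\phi)\le\delta^2\|u_\nu\|_2^2\le\delta^2$, (A.19) holds with $\bar q=\phi$.

For distinct $\nu$ and $\nu'$, (A.20) gives

$$\|u_\nu-u_{\nu'}\|_2^2=2-2e^{-|\nu-\nu'|^2/2}-\big(e^{-|\nu|^2/2}-e^{-|\nu'|^2/2}\big)^2\ge\tfrac12 .$$

Put $f=(q_\nu-q_{\nu'})/\phi$ and $g=(q_\nu+q_{\nu'})/\phi$, so that $\|f\|_2^2\ge\delta^2/2$. Since $\|u_\nu\|_3\le2e^{r^2/2}$, Hölder's inequality and (A.21) show that

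$$\int f^2g\,\phi\le2\|f\|_2^2+64\,\delta^3e^{3r^2/2}\le4\|f\|_2^2 .$$

By the Cauchy–Schwarz inequality,

$$H^2(q_\nu,q_{\nu'})\ge\tfrac12\int\frac{f^2}{g}\,\phi\ge\frac{\|f\|_2^4}{2\int f^2g\,\phi}\ge\frac{\delta^2}{16}.$$

Since $\log r\ge c\log\log(16+M)$, part (a) follows from Step 8.

### Step 10. Proof of Theorem 3.3(b)

Take $m=\min(k-1,\lfloor d/2\rfloor,\lfloor M\rfloor)$, which we may assume is large. Put $r^2=\frac18\log m$ and $d'=d-m\ge d/2$.

Let $\epsilon_1,\dots,\epsilon_m$ be the standard basis of $\mathbb R^m$. Let $\gamma=(\gamma_1,\dots,\gamma_m)$ have independent entries, each uniform on the sphere of radius $r$ in $\mathbb R^{d'}$. Put $\nu_l=(r\epsilon_l,\gamma_l)$, so that $|\nu_l|^2=2r^2$, and define

$$q_\gamma=(1-w)\phi+\frac wm\sum_{l=1}^m\phi(\cdot-\nu_l),\qquad w=\delta m^{3/8}.$$

Since $m\le M$, we have $w\le1/2$ for small $c_0$. Let $\bar q=E_\gamma(q_\gamma)$, so that $\bar q\ge\phi/2$. Then

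$$q_\gamma-\bar q=\delta\,\phi\,g_\gamma,\qquad\text{where}\quad g_\gamma=m^{-1/2}\sum_l(e_{\nu_l}-E_\gamma e_{\nu_l}).$$

For fixed $x$, the terms of $g_\gamma(x)$ are independent with zero mean. By (A.20), $\|e_{\nu_l}\|_4^4=e^{8r^2}=m$. For $l\ne l'$, the standard sub-Gaussian bound for a coordinate of a uniform point on a sphere gives

$$E_\gamma\langle e_{\nu_l}^2,e_{\nu_{l'}}^2\rangle=E\exp(4\gamma_l\cdot\gamma_{l'})\le\exp(8r^4/d')\le e .$$

Expanding the fourth power, we obtain $E_\gamma\|g_\gamma\|_4^4\le16+3e<25$. The set $\mathcal G=\{\gamma:\|g_\gamma\|_4^4\le50\}$ therefore has probability at least $1/2$. On that set,

$$\mathrm{KL}(q_\gamma,\bar q)\le\int(q_\gamma-\bar q)^2/\bar q\le2\delta^2\|g_\gamma\|_2^2\le15\delta^2 .$$

Call $\gamma$ and $\gamma'$ *close* if $|\gamma_l-\gamma_l'|\le2$ for at least $m/2$ values of $l$. A cap of chordal radius 2, on a sphere of radius $r\ge2$ in $\mathbb R^{d'}$, has probability at most $(2/r)^{d'-1}$. Hence the probability of being close to a given $\gamma'$ is at most $2^m(2/r)^{(d'-1)m/2}$. A greedy choice yields at least

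$$2^{-m-1}(r/2)^{(d'-1)m/2}$$

points of $\mathcal G$, no two of which are close. Let $\Omega$ consist of the corresponding densities $q_\gamma$. For large $m$ the number of points chosen is at least $\exp(cmd\log r)$.

It remains to prove separation. Write $x=(x_1,x_2)\in\mathbb R^m\times\mathbb R^{d'}$. For two of the chosen points,

$$f\equiv g_\gamma-g_{\gamma'}=m^{-1/2}\sum_le_{r\epsilon_l}(x_1)\,\{e_{\gamma_l}(x_2)-e_{\gamma_l'}(x_2)\}.$$

By (A.20), the Gram matrix of the functions $e_{r\epsilon_l}$ has unit diagonal, and all its other entries equal $e^{-r^2}$. Its smallest eigenvalue is $1-e^{-r^2}$. Therefore, for large $m$,

$$\|f\|_2^2\ge\frac{1-e^{-r^2}}{m}\sum_l\big(2-2e^{-|\gamma_l-\gamma_l'|^2/2}\big)\ge\tfrac12 .$$

Since $\|f\|_4\le2\cdot50^{1/4}$, Hölder's inequality gives $\|f\|_1\ge\|f\|_2^3/\|f\|_4^2\ge c$. Thus $V(q_\gamma,q_{\gamma'})=\frac12\delta\|f\|_1\ge c\delta$. In particular the chosen densities are distinct, and (A.19) holds. Finally, $\log r\ge c\log\log\min(k,d,M)$, and part (b) follows from Step 8. $\square$
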